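\documentclass[12pt,letterpaper,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb,mathtools}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\textup{M}}
\newcommand{\Lp}{\textup{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}

\begin{document}

\title[Quantitative norm convergence of multiple ergodic averages]{Quantitative norm convergence of ergodic averages
associated with three or more commuting actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove norm-variation estimates for multiple ergodic averages associated with $n\geq 3$ commuting measure preserving
transformations, and with $n$ commuting actions of a countable direct sum of copies of a finite abelian group.
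In $\textup{L}^2$ they hold for all variation exponents $r>2^{n-2}$, while the range previously known for transformations was $r>2^{n-1}$.
For triple averages the resulting range $r>2$ is optimal, except possibly for the endpoint.
\end{abstract}

\maketitle

\section{Introduction}

Suppose that $T_1,\ldots,T_n$ are commuting measure preserving transformations of a $\sigma$-finite measure space $(\Omega,\mathcal{F},\mu)$, and consider the averages
\begin{equation}\label{eqZ}
\M_N(f_1,\ldots,f_n) := \frac{1}{N}\sum_{t=0}^{N-1}\prod_{i=1}^{n} f_i\circ T_i^t .
\end{equation}
For bounded functions on a probability space they converge in $\Lp^2$.
This is due to Conze and Lesigne \cite{CL} for $n=2$ and to Tao \cite{Tao} in general; see also Walsh \cite{Walsh}.
For $n=1$ the convergence was quantified by the norm-variation estimates of \cite{JOR} and \cite{JKRW}, and Avigad and Rute \cite{AR} asked for similar results when $n\geq 2$.

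The first answer for two general commuting actions was given by Kova\v{c} \cite{Kovac} in the following setting.
Let $\mathbb{A}$ be a finite abelian group and let $\mathbb{A}^\omega$ be the direct sum of countably many copies of it.
Write $\Phi_N$ for the subgroup formed by the first $N$ summands.
If $T_1,\ldots,T_n$ are commuting measure preserving actions of $\mathbb{A}^\omega$, we put
\begin{equation}\label{eqA}
\M_N(f_1,\ldots,f_n) := \frac{1}{\#\Phi_N}\sum_{t\in\Phi_N}\prod_{i=1}^{n} f_i\circ T_i^t .
\end{equation}
The estimates in question have the form
\begin{equation}\label{eqvar}
\sup_{N_0<\cdots<N_m}\sum_{j=1}^{m}\big\|\M_{N_j}(f_1,\ldots,f_n)-\M_{N_{j-1}}(f_1,\ldots,f_n)\big\|_{\Lp^p}^{r}
\leq C_{n,p,r}\prod_{i=1}^{n}\|f_i\|_{\Lp^{np}}^{r},
\end{equation}
where the supremum is also taken over $m$. The main theorem of \cite{Kovac} is the case $n=2$, $r=p\geq 2$ for the averages \eqref{eqA}.

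Later work treated the averages \eqref{eqZ} with $p=2$.
Durcik, Kova\v{c}, \v{S}kreb, and Thiele \cite{DKST} obtained $r=2$ for $n=2$.
Durcik, Slav\'{\i}kov\'{a}, and Thiele \cite{DST} obtained $r>4$ for $n=3$.
They conjectured that $r\geq 2$ suffices for every $n$, and singled out $n=3$ as the point where the available techniques stop reaching this threshold.
Most recently, van Doorn, Durcik, Roos, Slav\'{\i}kov\'{a}, and Thiele \cite{DDRST} obtained $r>2^{n-1}$ for every $n\geq 3$.
Our main result halves this exponent, with the same norms on the right hand side.

\begin{theorem}\label{thmmain}
Let $n\geq 3$, $2\leq p<\infty$, and $r>2^{n-3}p$.
Then \eqref{eqvar} holds both for the averages \eqref{eqZ} and for the averages \eqref{eqA}, with a constant depending only on $n$, $p$, and $r$.
\end{theorem}

For $n=3$ the condition is $r>p$. Estimate \eqref{eqvar} is false for $r<p$, as we recall in Section \ref{secclosing}.
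Thus, the conjecture from \cite{DST} holds for three transformations, except possibly at $r=2$.
We do not settle that endpoint, and for $n\geq 4$ we do not reach the conjectured range.

Theorem \ref{thmmain} will follow from a bound for a given number of jumps.

\begin{theorem}\label{thmjumps}
For $n\geq 3$, either kind of averages, and any $N_0<\cdots<N_m$ we have
$$ \sum_{j=1}^{m}\big\|(\M_{N_j}-\M_{N_{j-1}})(f_1,\ldots,f_n)\big\|_{\Lp^2}^{2}
\leq C_n\, m^{1-2^{3-n}}\big(\log(m+1)\big)^{2n+6}\prod_{i=1}^{n}\|f_i\|_{\Lp^{2n}}^{2}. $$
\end{theorem}

The corresponding factor in \cite{DDRST} is $m^{1-2^{2-n}}$.
In particular, for small $\varepsilon>0$, triple averages of functions normalized in $\Lp^6$ have
$O(\varepsilon^{-2}\log^{12}(1/\varepsilon))$ jumps of size at least $\varepsilon$ in $\Lp^2$.
The previous bound was $O(\varepsilon^{-4})$.

In Section \ref{sectree} we prove an estimate for functions on finite sets, and in Section \ref{sectransfer} we transfer it to both groups.
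The heart of the matter is the case $n=3$.
We approximate one function by regularized least squares, using a family of product functions that grows from coarse to fine scales.
From this family we construct a smaller one for the second function, then a still smaller one for the first, and so on.
Each step costs a power of $\log m$, and $O(\log m)$ steps suffice.

Approximation by product functions through an energy increment goes back to Frieze and Kannan \cite{FK}.
Related decompositions appear in \cite{Tao} and \cite{Walsh}, and Zorin-Kranich \cite{ZK} used a regularity lemma to obtain cancellation for simplex Hilbert transforms.
The use of the spectrum of Gram operators in Lemma \ref{lemdom} was prompted by the matrix energy in the recent bound for the dyadic triangular Hilbert form \cite{OpenAI}.
No result of these papers is needed below.

\section{An estimate on trees of boxes}
\label{sectree}

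In this section all functions are real-valued or take values in Euclidean spaces, and $\E$ denotes an average over a finite set.
Constants implicit in $\lesssim$ depend only on $n$ and on the number $D$ introduced below. We fix $m\geq 1$ and write
$$ \ell:=\lceil\log_2(m+1)\rceil, \qquad W_n:=m^{1-2^{3-n}}\ell^{6}. $$

Let $S_0,\ldots,S_n$ be finite sets, each with nested partitions into \emph{cells} of levels $0,1,\ldots,m$.
The partitions of level $0$ are trivial, and every cell of level $k$ occupies the same fraction $\theta_k$ of its set.
Cells of different levels are regarded as different.
The parent of a cell $I$ is denoted by $\widehat{I}$, and the uniform probability measure on $I$ by $\nu_I$.

A \emph{box} of level $k$ is a product $Q=I\times J$, $J=J_1\times\cdots\times J_n$, of cells $I\subseteq S_0$, $J_i\subseteq S_i$ of level $k$. Its weight is $|Q|:=\theta_k^n$.
Deleting one side of a box gives a \emph{face}.
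A \emph{tree of multiplicity $D$} is a family $\cQ$ of boxes, closed under taking parents, in which each face belongs to at most $D$ boxes.
Consequently, if $\varphi\geq 0$ does not depend on one of the $n+1$ variables, then for each $k$
\begin{equation}\label{eqmult}
\sum_{Q\in\cQ\text{ of level }k}|Q|\,\E_Q\varphi\leq D\,\E\varphi .
\end{equation}
The symbol $\sum_Q$ will mean summation over the boxes $Q=I\times J$ in $\cQ$ of positive level.

Let $F_1,\ldots,F_n$ be functions of $(w,x)\in S_0\times(S_1\times\cdots\times S_n)$ such that $|F_i|\leq 1$ and $F_i$ does not depend on $x_i$. Put
$$ \alpha_i:=\E F_i^2,\qquad A_I(x):=\E_{w\in I}\prod_{i=1}^{n}F_i(w,x). $$

\begin{proposition}\label{proptree}
For $n\geq 3$ and any tree of multiplicity $D$ we have
$$ \sum_Q|Q|\,\E_{J}\big|A_I-A_{\widehat{I}}\big|^2\lesssim W_n\prod_{i=1}^{n}\alpha_i^{1/n}. $$
\end{proposition}

We may assume that all $\alpha_i$ are positive. It is convenient to compare $I$ with a sibling instead of its parent.
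Number the children of each cell of level $k-1$ in $S_0$ by the residues modulo $\theta_{k-1}/\theta_k$, and choose a residue $a_k$.
If $I$ has number $i$, let its \emph{twin} $I^*$ be the sibling with number $a_k-i$. Then $I^{**}=I$.
When $a_k$ is uniformly distributed, the mean of $A_{I^*}$ is $A_{\widehat I}$.
By Jensen's inequality we may therefore fix the residues and replace $\widehat{I}$ by $I^*$.
Adding the boxes $Q^*:=I^*\times J$ to $\cQ$ at most doubles the multiplicity, so we assume that $\cQ$ is closed under twins.

For a family $\Gamma=(\Gamma_Q)$ of functions $\Gamma_Q$ on $J$ define the seminorm
$$ \|\Gamma\|_{\cQ}^2:=\sum_Q|Q|\,\E_J|\Gamma_Q-\Gamma_{Q^*}|^2\leq 4\sum_Q|Q|\,\E_J|\Gamma_Q|^2 . $$
Writing $A_Q:=A_I$, it remains to prove
\begin{equation}\label{eqgoal}
\|A\|_{\cQ}^2\lesssim W_n\prod_{i=1}^{n}\alpha_i^{1/n}
\end{equation}
for all trees closed under twins.

\subsection{Least squares}
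Let $B$ be a linear map between Euclidean spaces and let $f$ be a vector in its target space.
The functional $\mathcal{L}(u):=\|f-Bu\|^2+\|u\|^2$ has the unique minimizer
\begin{equation}\label{eqmin}
u=B^*(1+BB^*)^{-1}f .
\end{equation}
With $s:=Bu$ and $\rho:=f-s$ we have
\begin{equation}\label{eqnormal}
u=B^*\rho,\qquad \|f\|^2=\|\rho\|^2+\|s\|^2+2\|u\|^2,
\end{equation}
and for every $u'$
\begin{equation}\label{eqgap}
\mathcal{L}(u')-\mathcal{L}(u)=\|B(u'-u)\|^2+\|u'-u\|^2 .
\end{equation}

An \emph{entry} $e$ for $F_1$ consists of a face $R_e=I_e\times J_{2,e}\times\cdots\times J_{n,e}$ and a function $d_e$ on $R_e$ with values in a Euclidean space.
A \emph{dictionary} is a finite indexed family of entries.
Given a cell $I\subseteq S_0$ and a point $x'=(x_2,\ldots,x_n)$, call $e$ \emph{active} if its level does not exceed that of $I$ and $I\times\{x'\}\subseteq R_e$.
Apply the above construction in $\Lp^2(\nu_I)$ with
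$$ f=F_1(\cdot,x'),\qquad Bu=\sum_{e\text{ active}}\langle u(e),d_e(\cdot,x')\rangle . $$
This gives coefficients $u_I$, a \emph{fit} $s_I$, and a \emph{residual} $\rho_I$, all depending on $x'$.
Set $u_I(e):=0$ for inactive entries, and
$$ \delta_I(x'):=\E_{I}|s_I-s_{\widehat I}|^2+\|u_I-u_{\widehat I}\|^2 . $$
The same definitions apply to the other functions $F_i$.

\begin{lemma}\label{lemfit}
The following hold for every dictionary and every $x'$.
\begin{itemize}
\item[(a)] $u_I(e)=\E_I\,\rho_I d_e$ for each active $e$.
\item[(b)] Each of $\|u_I\|^2$, $\E_I s_I^2$, $\E_I\rho_I^2$ is at most $\E_IF_1^2\leq 1$.
\item[(c)] If $I_0$ has level $t$, then $\sum_{k>t}\E_{I\subseteq I_0\textup{ of level }k}\,\delta_I\leq\E_{I_0}F_1^2$.
\end{itemize}
In particular, $\sum_Q|Q|\,\E_J\delta_I\lesssim\alpha_1$.
\end{lemma}

\begin{proof}
Parts (a) and (b) restate \eqref{eqnormal}.
Entries active for $\widehat I$ stay active for its children.
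The functionals of the children, evaluated at $u_{\widehat I}$, average to the minimum for $\widehat I$.
By \eqref{eqgap}, the average of $\delta_I$ over the children equals the decrease of the average minimum.
These decreases telescope, which proves (c). The last claim follows from \eqref{eqmult}.
\end{proof}

Write $\Psi:=F_2\cdots F_n$ and take $\Lambda>0$.
For each $Q\in\cQ$ of positive level and each $\xi\in J_1$, define an entry $(Q,\xi)$ on the face $I\times J_2\times\cdots\times J_n$ by
\begin{equation}\label{eqslices}
d_{Q,\xi}(w,x'):=(\Lambda\,\#J_1)^{-1/2}\,\Psi(w,\xi,x').
\end{equation}
If a dictionary contains these entries, then Lemma \ref{lemfit}(a) gives
$$ \E_{x_1\in J_1}|\E_I\rho_I\Psi|^2=\Lambda\sum_{\xi\in J_1}u_I(Q,\xi)^2\leq\Lambda\delta_I, $$
since the entries $(Q,\xi)$ are inactive for $\widehat I$. Therefore
\begin{equation}\label{eqresidual}
\sum_Q|Q|\,\E_J|\E_I\rho_I\Psi|^2\lesssim\Lambda\alpha_1 .
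\end{equation}

\subsection{Removing one variable}
The next lemma replaces a function of $(w,y)$ by functions of $w$ alone, at a logarithmic cost.
Here $y$ ranges over one of the sets $S_1,\ldots,S_n$. Put
$$ L:=14\ell^2,\qquad \kappa:=20\ell^2(2L+1)\lesssim\ell^4 . $$

\begin{lemma}\label{lemdom}
Let $I_0,Y_0$ be cells of level $t$. Let $K$ be a Euclidean space valued function on $I_0\times Y_0$ with $|K|^2\leq h$, where $h>0$.
To each cell $Y\subseteq Y_0$ of level greater than $t$ one can assign a function $a_Y$ on $I_0$, with values in a Euclidean space independent of $K$, so that the following hold.
\begin{itemize}
\item[(a)] $|a_Y|^2\leq\kappa h$.
\item[(b)] $\sum_{k>t}\E_{Y\subseteq Y_0\textup{ of level }k}\,\E_{I_0}|a_Y|^2\leq\kappa\,\E_{I_0\times Y_0}|K|^2$.
\item[(c)] Let $I\subseteq I_0$ and $Y\subseteq Y_0$ have level $k>t$, and let $\sigma=\varphi\,\nu_I-\varphi'\,\nu_{I^*}$ for some real functions $\varphi,\varphi'$. Then
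$$ \E_{y\in Y}\Big|\int K(w,y)\,d\sigma(w)\Big|^2\leq\sum_{Y'}\Big|\int a_{Y'}\,d\sigma\Big|^2+2^{1-L}h\,\big(\E_I\varphi^2+\E_{I^*}\varphi'^2\big), $$
where $Y'$ runs over the cells of levels $t+1,\ldots,k$ containing $Y$.
\end{itemize}
\end{lemma}

\begin{proof}
For $w\in I_0$ and $k\geq t$ consider the cells of levels $t+1,\ldots,k$ that contain $w$, together with their twins.
Let $\mathcal{U}_k(w)$ be the direct sum of the spaces $\Lp^2(\nu_{I'})$ over these cells $I'$.
These spaces increase with $k$, and we view them inside the direct sum over all cells.
For a cell $Y\subseteq Y_0$ of level $k$ define an operator from $\mathcal{U}_k(w)$ to the vector-valued space $\Lp^2(\nu_Y)$ by
$$ Sv:=\sum_{I'}\E_{w'\in I'}\,v_{I'}(w')K(w',\cdot). $$
Then $\|S\|^2\leq 2mh$. For each $\lambda=2^ih$ with $|i|\leq L$, let $v_Y^\lambda(w)$ be the minimizer \eqref{eqmin} for $B=\lambda^{-1/2}S$ and $f=K(w,\cdot)$.
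We have $|v_Y^\lambda(w)|^2\leq h$ and $v_{Y_0}^\lambda=0$.

Fix $w$ and $\lambda$. Let $\mathcal{L}_k$ be the minimal value of the functional, averaged over the cells $Y\subseteq Y_0$ of level $k$.
If $t\leq j<k$ and $Y_j$ denotes the ancestor of $Y$ of level $j$, then \eqref{eqgap} gives, as in Lemma \ref{lemfit},
\begin{equation}\label{eqrow}
\E_{Y\text{ of level }k}\big|v_Y^\lambda(w)-v_{Y_j}^\lambda(w)\big|^2\leq\mathcal{L}_j-\mathcal{L}_k,
\qquad \mathcal{L}_t=\E_{Y_0}|K(w,\cdot)|^2 .
\end{equation}

We use the binary decomposition from the Rademacher--Menshov argument.
For $k>t$ obtain $k^-$ by subtracting from $k$ the largest power of $2$ dividing $k-t$.
Iterating $k\mapsto k^-$ reaches $t$ in at most $\ell$ steps, and each integer lies in at most $\ell$ of the intervals $(k^-,k]$.
For $Y$ of level $k$ define
$$ a_Y:=(5\ell)^{1/2}\big(v_Y^\lambda-v_{Y_{k^-}}^\lambda\big)_{\lambda}. $$
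Part (a) is immediate, and part (b) follows by summing \eqref{eqrow}.

In part (c), the space $\mathcal{U}_k(w)$ and the operator $S$ are the same for all $w\in I\cup I^*$.
Put $C:=SS^*$ and $g:=\int K(w,\cdot)\,d\sigma(w)$. Since \eqref{eqmin} is linear in $f$,
$$ \Big|\int v_Y^\lambda\,d\sigma\Big|^2=\big\langle\lambda C(\lambda+C)^{-2}g,g\big\rangle . $$
If $\zeta\in[2^{-L}h,2mh]$, then one of our values $\lambda$ satisfies $\lambda\leq\zeta\leq 2\lambda$, and hence $\lambda\zeta/(\lambda+\zeta)^2\geq 1/5$.
Denoting by $\Pi$ the spectral projection of $C$ associated with $[0,2^{-L}h)$, we get
$$ \|g\|^2\leq 5\sum_\lambda\Big|\int v_Y^\lambda\,d\sigma\Big|^2+\|\Pi g\|^2 . $$
Telescope $v_Y^\lambda$ along $k,k^-,\ldots,t$ and apply the Cauchy--Schwarz inequality. This bounds the first term by the sum in (c).
Finally, $g=Sv$ for some $v$ with $\|v\|^2\leq 2(\E_I\varphi^2+\E_{I^*}\varphi'^2)$, while $\|\Pi S\|^2\leq 2^{-L}h$. This bounds the second term.
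\end{proof}

\subsection{Three functions}
Now let $n=3$. Write the boxes as $I\times X\times Y\times Z$ and the functions as
$$ F(w,y,z),\qquad G(w,x,z),\qquad H(w,x,y). $$
By symmetry we may assume that their mean squares satisfy $\alpha\leq\beta\leq\gamma$.
From $A_I^2\leq\E_IF^2$ and \eqref{eqmult} we get $\|A\|_{\cQ}^2\lesssim m\alpha$, which proves \eqref{eqgoal} if $\gamma>m^3\alpha$.
We therefore assume $\gamma\leq m^3\alpha$ and show that
\begin{equation}\label{eqthree}
\|A\|_{\cQ}^2\lesssim\ell^6\sqrt{\alpha\beta} .
\end{equation}
This suffices, because $\sqrt{\alpha\beta}\leq(\alpha\beta\gamma)^{1/3}$. Put
$$ \tau:=\sqrt{\alpha/\beta}\in[m^{-3/2},1],\qquad \Lambda_F:=2D^2\kappa/\tau,\qquad \Lambda_G:=2D^2\kappa\tau, $$
so that $\Lambda_F\alpha=\Lambda_G\beta\lesssim\ell^4\sqrt{\alpha\beta}$.

All entries for $F$ will have the form
$$ d_e(w,y,z)=b_e(w,y)\,c_e(w,z), $$
where $c_e$ is scalar with $|c_e|\leq 1$, and $b_e$ is vector-valued with a specified bound $|b_e|^2\leq h_e$.
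Entries for $G$ will have the same form, with $x$ in place of $y$.
The \emph{mass} of an entry of level $t$ is $\theta_t^3\,\E_{R_e}|b_e|^2$, and the mass of a dictionary is the sum of the masses of its entries.
The \emph{height} of a dictionary is the maximum of $\sum_e h_e\mathbf{1}_{R_e}$.

Let $e$ be an entry for $F$ of level $t$, with $R_e=I_e\times Y_e\times Z_e$.
For each $x\in S_1$ apply Lemma \ref{lemdom} on $I_e\times Y_e$ to
$$ K(w,y)=H(w,x,y)\,b_e(w,y),\qquad h=h_e, $$
and call the resulting functions $a^{e,x}_Y$.
For each $P=I\times X\times Y\times Z\in\cQ$ of level greater than $t$ with $I\times Y\times Z\subseteq R_e$, define the \emph{successor} $(e,P)$.
It is the entry for $G$ on $I\times X\times Z$ given by
$$ b_{e,P}(w,x):=\Lambda_G^{-1/2}a^{e,x}_Y(w),\qquad c_{e,P}:=c_e,\qquad h_{e,P}:=\kappa h_e/\Lambda_G . $$
Successors of entries for $G$ are entries for $F$, defined symmetrically with $\Lambda_F$.

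The level $t$ ancestor of $P$ is one of at most $D$ boxes with face $R_e$, and the face $I\times X\times Y$ leaves at most $D$ choices of $P$.
By Lemma \ref{lemdom}(b), passing from a dictionary for $F$ to the family of all its successors multiplies the mass by at most $D^2\kappa/\Lambda_G=1/(2\tau)$.
It multiplies the height by at most $Dm\kappa/\Lambda_G\leq m/(2\tau)$, since a point $(w,x,z)$ lies in the corresponding face of at most $Dm$ boxes $P$.
For dictionaries for $G$ the two factors are $\tau/2$ and $m\tau/2$.

Let $\cE_0$ consist of the entries \eqref{eqslices} with $\Lambda=1$. They have the required form, with
$$ b(w,y)=(\#X)^{-1/2}H(w,\xi,y),\qquad c(w,z)=G(w,\xi,z),\qquad h=1/\#X . $$
This dictionary has mass at most $Dm\gamma$ and height at most $Dm$.
For $0\leq j<7\ell$ let $\cE_{j+1}$ consist of all successors of the entries of $\cE_j$.
Then $\cE_j$ has mass $\lesssim 2^{-j}m^6\alpha$ and height $\lesssim 2^{-j}m^{j+3}$. Thus
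\begin{equation}\label{eqsizes}
\operatorname{mass}(\cE_{7\ell})\lesssim\frac{\alpha}{m},\qquad \sum_{j=0}^{7\ell}\operatorname{height}(\cE_j)\lesssim m^{7\ell+3}.
\end{equation}

Define $\cD_j$ as the disjoint union of $\cE_j,\cE_{j+2},\cE_{j+4},\ldots$, using only indices up to $7\ell$.
Let $s^j$ and $\rho^j$ be the fit and the residual with respect to $\cD_j$, of the function $F$ if $j$ is even and of the function $G$ if $j$ is odd.
Note that $s^j=0$ for $j>7\ell$. For families $f_I(w,y,z)$ and $g_I(w,x,z)$ we write
$$ [f,g]_Q(x,y,z):=\E_{w\in I}\,f_I\,g_I\,H . $$

\begin{lemma}\label{lempair}
Let $i,j\geq 0$ have opposite parity, with $i\leq j+1$.
If $j$ is even, then $\|[s^j,\rho^i]\|_{\cQ}^2\lesssim\ell^4\sqrt{\alpha\beta}$.
If $j$ is odd, then the same bound holds for $[\rho^i,s^j]$.
\end{lemma}

\begin{proof}
Suppose that $j$ is even, and abbreviate $s=s^j$, $\rho=\rho^i$, $\Gamma=[s,\rho]$.
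Superscripts $F$ and $G$ on $u$ and $\delta$ refer to the dictionaries $\cD_j$ and $\cD_i$, respectively.
Introduce the signed measure
$$ \sigma_Q:=\rho_I\,\nu_I-\rho_{I^*}\,\nu_{I^*}, $$
which depends on $(x,z)$ but not on $y$. Then
$$ \Gamma_Q-\Gamma_{Q^*}=\E_I(s_I-s_{\widehat I})\rho_IH-\E_{I^*}(s_{I^*}-s_{\widehat I})\rho_{I^*}H+\Theta_Q,
\qquad \Theta_Q:=\int s_{\widehat I}\,H\,d\sigma_Q . $$
Lemma \ref{lemfit}(b) gives $\E_I\rho_I^2\leq\E_IG^2$ and $\Gamma_Q^2\leq\E_IG^2$. Put $\eta_Q:=\min(1,\delta^F_I+\delta^F_{I^*})$.
Using the last display when $\eta_Q<1$, and the bound on $\Gamma$ when $\eta_Q=1$, we obtain
\begin{equation}\label{eqsplit}
|\Gamma_Q-\Gamma_{Q^*}|^2\lesssim\eta_Q\big(\E_IG^2+\E_{I^*}G^2\big)+\Theta_Q^2 .
\end{equation}

Consider the first term. Since $\eta_Q=\eta_{Q^*}$, it is enough to treat $\eta_Q\E_IG^2$.
Fix $z$, and for a square $R=I\times X$ of level $k\geq 1$ let $\varpi_R$ be the sum of $\theta_k^2\,\E_{y\in Y}\eta_Q$ over the boxes $Q=R\times Y\times Z\in\cQ$ with $z\in Z$.
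If $R_0$ has level $t$, then the sum of $\varpi_R$ over $R_0$ and its descendants is $\lesssim\theta_t^2$.
Indeed, the boxes involved descend from at most $D$ boxes of level $t$.
For these boxes themselves we use $\eta_Q\leq 1$, and for their proper descendants we use Lemma \ref{lemfit}(c).
The martingale Carleson embedding theorem states that such a condition implies
$\sum_R\varpi_R(\E_R\phi)^2\lesssim\E\phi^2$ for every function $\phi$ on $S_0\times S_1$.
Apply it to $\phi=G(\cdot,\cdot,z)^2$. As $\eta_Q$ does not depend on $x$ and $G$ does not depend on $y$,
\begin{align*}
\sum_Q|Q|\,\E_J\big(\eta_Q\E_IG^2\big)&=\E_z\sum_R\varpi_R\,\E_RG^2\\
&\leq\Big(\E_z\sum_R\varpi_R\Big)^{1/2}\Big(\E_z\sum_R\varpi_R(\E_RG^2)^2\Big)^{1/2}\lesssim\sqrt{\alpha\beta}.
\end{align*}

We turn to $\Theta_Q$. Expanding $s_{\widehat I}$ and using $\|u^F_{\widehat I}\|\leq 1$, we get
\begin{equation}\label{eqexpand}
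\Theta_Q^2\leq\sum_{e}\Big|\int H\,b_e\,c_e\,d\sigma_Q\Big|^2 .
\end{equation}
The sum is over the entries of $\cD_j$ active for $\widehat I$, a set that is the same for all $(y,z)\in Y\times Z$.
Each term is at most $2\E_I|b_e|^2+2\E_{I^*}|b_e|^2$.
Hence the entries from $\cE_{7\ell}$ contribute $\lesssim m\operatorname{mass}(\cE_{7\ell})\lesssim\alpha$ to $\sum_Q|Q|\,\E_J\Theta_Q^2$.

All successors of the remaining entries belong to $\cD_i$.
For these entries fix $(x,z)\in X\times Z$, average over $y\in Y$, and apply Lemma \ref{lemdom}(c) to the measure $c_e\sigma_Q$.
By \eqref{eqmult} and \eqref{eqsizes}, the terms containing $2^{1-L}h_e$ contribute altogether
$$ \lesssim 2^{-L}m^{7\ell+3}\cdot m\beta\leq 2^{-L}m^{7\ell+7}\alpha\leq\alpha . $$
What is left is
\begin{equation}\label{eqmainterm}
\Lambda_G\sum_e\sum_P\Big|\int d_{e,P}\,d\sigma_Q\Big|^2,
\end{equation}
where $P$ runs over $Q$ and its ancestors of level greater than that of $e$.
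When $P=Q$, the function $d_{e,Q}$ is understood to equal $d_{e,Q^*}$ on $I^*$, since both are given by the same formula.
Put $P':=P$ for $P\neq Q$, and $P':=Q^*$ for $P=Q$. Lemma \ref{lemfit}(a) gives
$$ \int d_{e,P}\,d\sigma_Q=u^G_I(e,P)-u^G_{I^*}(e,P') . $$
Moreover, $u^G_{\widehat I}(e,P)=u^G_{\widehat I}(e,P')$, because for $P=Q$ both entries are inactive for $\widehat I$.
Subtracting this common value, we see that \eqref{eqmainterm} is at most $2\Lambda_G(\delta^G_I+\delta^G_{I^*})$.
By Lemma \ref{lemfit} its total contribution is $\lesssim\Lambda_G\beta\lesssim\ell^4\sqrt{\alpha\beta}$.
Together with \eqref{eqsplit} this proves the first claim.

For odd $j$ exchange the roles of $(F,y)$ and $(G,x)$.
The main term then contributes $\lesssim\Lambda_F\alpha=\Lambda_G\beta$, and the other terms obey the same bounds as before.
\end{proof}

We can now prove \eqref{eqthree}. Start from
$$ A=[\rho^0,G]+[s^0,\rho^1]+[s^0,s^1], $$
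and note that for even $j$
$$ [s^j,s^{j+1}]-[s^{j+2},s^{j+3}]=[\rho^{j+2},s^{j+1}]-[\rho^{j},s^{j+1}]+[s^{j+2},\rho^{j+3}]-[s^{j+2},\rho^{j+1}] . $$
Since $s^j=0$ for $j>7\ell$, we have written $A$ as $[\rho^0,G]$ plus $O(\ell)$ terms covered by Lemma \ref{lempair}.
By \eqref{eqresidual} we also have $\|[\rho^0,G]\|_{\cQ}^2\lesssim\alpha$.
The triangle inequality gives \eqref{eqthree}.

\subsection{More functions}
Let $n\geq 4$ and suppose that \eqref{eqgoal} holds for $n-1$ functions.
We may assume that $\alpha_1$ is the smallest of the numbers $\alpha_i$, and we put $\alpha':=\prod_{i\geq 2}\alpha_i^{1/(n-1)}$.
Use the dictionary \eqref{eqslices}, with $\Lambda\geq 1$ to be chosen, and split
$$ A_I=\E_I\rho_I\Psi+\E_I(s_I-s_{\widehat I})\Psi+\E_Is_{\widehat I}\Psi . $$
By \eqref{eqresidual} and Lemma \ref{lemfit}, the first two terms have squared seminorms $\lesssim\Lambda\alpha_1$.
For the third we use, as in \eqref{eqexpand},
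$$ \big|(\E_I-\E_{I^*})s_{\widehat I}\Psi\big|^2\leq\sum_{(P,\xi)}\big|(\E_I-\E_{I^*})d_{P,\xi}\Psi\big|^2 . $$
Here $P$ shares its face opposite to $J_1$ with a proper ancestor $Q_0$ of $Q$, and each $Q_0$ allows at most $D$ boxes $P$.

Fix $Q_0$, $P$, $\xi$, and a point $x_1$ in the side $J_1(Q_0)$.
Take the boxes of $\cQ$ descending from $Q_0$ for which $x_1\in J_1$, and delete their sides $J_1$.
They form a tree of multiplicity $D$, closed under twins, with root the corresponding face of $Q_0$.
Apply the induction hypothesis to this tree and to the functions
$$ F_i(w,\xi,x')\,F_i(w,x_1,x'),\qquad i=2,\ldots,n, $$
whose absolute values are at most $|F_i(w,x_1,x')|$.
Then average over $\xi$ and $x_1$, and sum over $P$ and $Q_0$.
By H\"older's inequality and \eqref{eqmult}, the squared seminorm of the third term is
$$ \lesssim\frac{W_{n-1}}{\Lambda}\sum_{Q_0}|Q_0|\prod_{i\geq 2}\big(\E_{Q_0}F_i^2\big)^{1/(n-1)}\lesssim\frac{mW_{n-1}\alpha'}{\Lambda}. $$
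The choice $\Lambda=(mW_{n-1}\alpha'/\alpha_1)^{1/2}$ yields
$$ \|A\|_{\cQ}^2\lesssim(mW_{n-1})^{1/2}(\alpha_1\alpha')^{1/2}\leq W_n\,\alpha_1^{1/n}(\alpha')^{(n-1)/n}. $$
This is \eqref{eqgoal}, and Proposition \ref{proptree} is proved.

\section{The transference argument}
\label{sectransfer}

We follow Calder\'on's principle \cite{Calderon}. From now on implicit constants depend only on $n$, and we omit the functions from the notation $\M_N$.
Suppose first that $|f_i|\leq\mathbf{1}_{E_i}$ for sets $E_i$ of finite measure, and put $\cA:=\prod_i\mu(E_i)^{1/n}$. We claim that
\begin{equation}\label{eqrestricted}
\sum_{j=1}^{m}\|\M_{N_j}-\M_{N_{j-1}}\|_{\Lp^2}^2\lesssim\ell\,W_n\,\cA .
\end{equation}
By multilinearity we may take the functions to be real.

\subsection{Actions of $\mathbb{A}^\omega$}
Let $S_0=\cdots=S_n=\Phi_{N_m}$, with the cosets of $\Phi_{N_{m-k}}$ as cells of level $k$.
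The boxes with $I=J_1+\cdots+J_n$ form a tree of multiplicity $1$. For $\omega\in\Omega$ define
$$ F_i(w,x):=f_i\Big(T_i^{\,w-\sum_{j\neq i}x_j}\prod_{j\neq i}T_j^{x_j}\,\omega\Big). $$
If $I\times J$ is a box of level $k$ in the tree and $x\in J$, then
$$ A_I(x)-A_{\widehat I}(x)=(\M_{N_{m-k}}-\M_{N_{m-k+1}})(T_1^{x_1}\cdots T_n^{x_n}\omega). $$
Integrate Proposition \ref{proptree} in $\omega$. Since $\int\alpha_i\,d\mu\leq\mu(E_i)$, H\"older's inequality gives \eqref{eqrestricted}, even without the factor $\ell$.

\subsection{Commuting transformations}
For a finitely supported $\psi\colon\mathbb{Z}\to\mathbb{R}$ vanishing on the negative integers write
$$ \M_\psi:=\sum_t\psi(t)\prod_i f_i\circ T_i^t, $$
so that $\|\M_\psi\|_{\Lp^2}\leq\|\psi\|_{\ell^1}\cA^{1/2}$. Put $\eta_j:=1-N_{j-1}/N_j$ and
$$ \chi_j:=\eta_j^{-1}\big(N_j^{-1}\mathbf{1}_{[0,N_j)}-N_{j-1}^{-1}\mathbf{1}_{[0,N_{j-1})}\big). $$
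Then $\M_{N_j}-\M_{N_{j-1}}=\eta_j\M_{\chi_j}$.
The kernel $\chi_j$ has sum zero, $\ell^1$ norm $2$, and total variation $2/(\eta_jN_{j-1})$.

The indices with $\eta_j\leq 1/m$ contribute at most $4\cA$ to \eqref{eqrestricted}.
Sort the others into classes by $2^{-i-1}<\eta_j\leq 2^{-i}$, $i\geq 0$.
We have $N_j\geq e^{\eta_j}N_{j-1}$. Therefore the $i$-th class, listed in increasing order, splits by residues into $O(2^i\ell)$ groups in which $j<j'$ implies $N_{j'-1}\geq m^2N_j$.
As $\sum_i2^i\ell\,4^{-i}\lesssim\ell$, it suffices to show for one group $j_1>\cdots>j_q$ that
\begin{equation}\label{eqgroup}
\sum_{k=1}^{q}\|\M_{\psi_k}\|_{\Lp^2}^2\lesssim W_n\,\cA,\qquad\text{where }\psi_k:=\chi_{j_k}.
\end{equation}

For $1\leq k<q$ let $\lambda_k$ be the power of $2$ in $[2N_{j_{k+1}},4N_{j_{k+1}})$, and put $\lambda_q:=1$.
Choose a power of two $K\geq\max(\lambda_1,N_{j_1})$ and put $\lambda_0:=2^nK$.
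Let $S_0=\cdots=S_n=\{0,\ldots,\lambda_0-1\}$, with the dyadic intervals of length $\lambda_k$ as cells of level $k$.
Denote by $\mathsf{E}_k$ the operator of averaging over these cells in $S_0$. With $c:=n\lambda_0$ define
$$ F_i(w,x):=f_i\Big(T_i^{\,c+w-\sum_{j\neq i}x_j}\prod_{j\neq i}T_j^{c+x_j}\,\omega\Big),\qquad G_x(w):=\prod_{i=1}^{n}F_i(w,x). $$
All exponents are nonnegative, so invertibility is not needed.
For $x\in[0,K)^n$ and $\bar x:=x_1+\cdots+x_n$ we have
$$ \M_{\psi_k}(T_1^{c+x_1}\cdots T_n^{c+x_n}\omega)=\sum_t\psi_k(t)\,G_x(\bar x+t). $$

The kernel $\psi_k(\cdot-\bar x)$ changes by at most $8/m$ in the $\ell^1$ norm when we apply $\mathsf{E}_k$ to it.
Indeed, for $k<q$ the change is at most $\lambda_k\cdot 2m/N_{j_k-1}$, and for $k=q$ it is zero.
Replacing $G_x$ by $\mathsf{E}_kG_x$ in the last display thus causes an error of at most $8\cA^{1/2}/m$ in $\Lp^2(\mu)$.

Call $x\in[0,K)^n$ \emph{$k$-good} if $\bar x,\ldots,\bar x+N_{j_k}-1$ lie in one cell of level $k-1$.
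Every $x$ is $1$-good. For $k\geq 2$ at least half of the points are $k$-good, because $\bar x$ is uniformly distributed modulo $\lambda_{k-1}\geq 2N_{j_k}$.
For such $x$ we may subtract $\mathsf{E}_{k-1}G_x$, since $\psi_k$ has sum zero.
Let $t_1,\ldots,t_q$ be independent random integers with distributions $|\psi_k|/2$.
By the Cauchy--Schwarz inequality, the left hand side of \eqref{eqgroup} is at most a constant times $\cA$ plus a constant times the expectation of
\begin{equation}\label{eqshifted}
\int_\Omega\sum_{k=1}^{q}K^{-n}\sum_{x\text{ is $k$-good}}\big|(\mathsf{E}_k-\mathsf{E}_{k-1})G_x(\bar x+t_k)\big|^2\,d\mu .
\end{equation}

Fix the integers $t_k$. Let $\cQ$ consist of the root and of the boxes $I\times J$ of levels $k\geq 1$ for which some $x\in J$ satisfies
$$ \bar x\in I,\qquad\text{or}\qquad \bar x+t_k\in I\ \text{ and }\ \bar x\in\widehat I . $$
This family is closed under taking parents.
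Any $n$ sides of one of its boxes confine the remaining side to two intervals of length $O(\lambda_k)$, so its multiplicity is $O(1)$.
The integrand in \eqref{eqshifted} is at most $2^{n^2}$ times the sum in Proposition \ref{proptree}.
That proposition, which applies with $q\leq m$ levels, and H\"older's inequality in $\omega$ prove \eqref{eqgroup}. Hence \eqref{eqrestricted} holds.

\subsection{General functions}
Let $\mathcal{T}$ be the $n$-linear operator $(\M_{N_j}-\M_{N_{j-1}})_{j=1}^{m}$ with values in $\ell^2(\Lp^2)$, and normalize $\|f_i\|_{\Lp^{2n}}=1$.
Cutting $|f_i|$ at the values of its decreasing rearrangement at the points $2^a$, we write
$$ f_i=\sum_{a\in\mathbb{Z}}c_{i,a}\,2^{-a/(2n)}f_{i,a},\qquad |f_{i,a}|\leq\mathbf{1}_{E_{i,a}},\quad \mu(E_{i,a})\leq 2^a,\quad \sum_a|c_{i,a}|^{2n}\lesssim 1 . $$
Every tuple in $\mathbb{Z}^n$ is uniquely of the form $(a+d_1,\ldots,a+d_n)$ with $\min_id_i=0$.
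Put $|d|:=\sum_id_i$ and
$$ \mathcal{T}_{a,d}:=2^{-a/2-|d|/(2n)}\,\mathcal{T}(f_{1,a+d_1},\ldots,f_{n,a+d_n}) . $$
Each component of $\mathcal{T}_{a,d}$ has $\Lp^1$ norm at most $2\cdot 2^{a/2-|d|/(2n)}$ and $\Lp^\infty$ norm at most $2\cdot 2^{-a/2-|d|/(2n)}$.
Together with \eqref{eqrestricted} this gives
$$ |\langle\mathcal{T}_{a,d},\mathcal{T}_{a',d}\rangle|\lesssim\min\big(\ell W_n,\ m\,2^{-|a-a'|/2-|d|/n}\big). $$
By H\"older's inequality, $\sum_a\prod_i|c_{i,a+d_i}|^2\lesssim 1$. Schur's test now shows that
$$ \Big\|\sum_a\Big(\prod_ic_{i,a+d_i}\Big)\mathcal{T}_{a,d}\Big\|_{\ell^2(\Lp^2)}^2\lesssim\min\big(\ell^2W_n,\ m\,2^{-|d|/n}\big). $$
There are $O((k+1)^{n-2})$ tuples $d$ with $|d|=k$.
We sum the square roots of these bounds, using the first bound for $|d|\leq 2n\ell$ and the second for larger $|d|$.
The result is $\|\mathcal{T}(f_1,\ldots,f_n)\|_{\ell^2(\Lp^2)}^2\lesssim\ell^{2n}W_n$, which is Theorem \ref{thmjumps}.

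Finally, we deduce Theorem \ref{thmmain}.
Given $N_0<\cdots<N_m$, let $\varepsilon_k$ be the $k$-th largest of the numbers $\|\M_{N_j}-\M_{N_{j-1}}\|_{\Lp^2}$.
Theorem \ref{thmjumps}, applied to the at most $2k$ endpoints of the $k$ largest jumps, gives
$$ \varepsilon_k\lesssim k^{-2^{2-n}}\big(\log(k+1)\big)^{n+3}. $$
The $r$-th powers of these bounds are summable when $r>2^{n-2}$, which proves the case $p=2$.
The operator $\mathcal{T}$ also maps $(\Lp^\infty)^n$ to $\ell^\infty(\Lp^\infty)$ with norm at most $2$.
Multilinear complex interpolation \cite[Theorems 4.4.1 and 5.1.2]{BL} between the two estimates gives \eqref{eqvar} for $2<p<\infty$ and $r>2^{n-3}p$.

\section{Closing remarks}
\label{secclosing}

The condition $r\geq p$ is necessary in \eqref{eqvar}, already when $f_2=\cdots=f_n=1$.
Take $\mathbb{A}=\mathbb{Z}/2\mathbb{Z}$ and $\Omega=\{1,\ldots,m\}\times\{-1,1\}^m$ with the uniform probability measure.
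Let the $j$-th summand of $\mathbb{A}^\omega$ act through $T_1$ by changing the $j$-th sign, let the other actions be trivial, and put $f_1(j,\epsilon)=\epsilon_j$.
Then $\M_N=f_1\mathbf{1}_{\{j>N\}}$ has $m$ jumps of size $m^{-1/p}$ in $\Lp^p$.
For the averages \eqref{eqZ} one obtains the same effect from $m$ disjoint circles rotated by rapidly decreasing angles.

Two parts of the conjecture from \cite{DST} remain open.
The first is the endpoint $r=2$ for $n=3$.
Our proof uses about $\log m$ dictionaries and gives the same bound for each of them, so the endpoint would require a further gain that is summable over the dictionaries.

The second is the range $2\leq r\leq 2^{n-2}$ for $n\geq 4$.
Lemma \ref{lemdom} keeps the entries in product form because the function $Hb_e$ does not depend on $z$.
With four or more functions, $H$ is replaced by a product that involves all the variables.
We do not know a substitute for Lemma \ref{lemdom} in that situation.
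The induction that we use instead doubles the variation exponent with each additional function.

\end{document}
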